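\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\A}{{\cal A}}
\newcommand{\e}{{\bf e}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Bs}{\operatorname{Bs}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\qed}{\hbox{\rule[-2pt]{3pt}{6pt}}\vskip3mm}
\newcommand{\pf}{\noindent{\it Proof.} }

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{problem}{Problem}

\title{On the Dimensions of Singular Loci of Theta Divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
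\noindent
The Andreotti-Mayer loci $N_0,\dots,N_{g-2}$ in the moduli space of
principally polarized abelian varieties of dimension $g$ are proved to be
all distinct. Along the way Debarre's description of components of these
loci, known for three polarization types, is extended to every type.
For large $g$ each even codimension $\geq4$ of the singular locus is also
realized on an abelian variety with endomorphism ring $\Z$.
\end{abstract}

\section{Introduction}
Let $\A_g$ be the moduli space of complex principally polarized abelian
varieties $(A,\Theta)$ of dimension $g$ and $N_k\subset\A_g$ the locus where
$\dim\Sing\Theta\geq k$. Our aim is to show that $\dim\Sing\Theta$ takes every
value between $0$ and $g-2$, that is, that no two of the loci
$N_0,\dots,N_{g-2}$ coincide.

These loci were introduced by Andreotti and Mayer \cite{AM} in their work on
the Schottky problem. They proved that Jacobians fill a component of $N_{g-4}$
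and hyperelliptic Jacobians a component of $N_{g-3}$. The two ends of the
chain are now well understood. The locus $N_0$ is a divisor \cite{B} and $N_1$
has codimension at least two \cite{M}. The locus $N_{g-2}$ consists of products
\cite{EL}. Recently $N_{g-3}\backslash N_{g-2}$ was identified with the
hyperelliptic locus in \cite{HJ,MP}, using \cite{Ch}. In between there are
lower bounds for the codimension of $N_k$ \cite{CG1,CG2} and for its dimension
\cite{AC}. They do not decide whether $N_k=N_{k+1}$ can happen, and this
question is recorded as open in Grushevsky's surveys \cite{G1,G2}.

Put $c=g-\dim\Sing\Theta$. Products, Jacobians and Prym varieties \cite{D2} give
$c=2,3,4,6$. The work closest to ours is that of Debarre \cite{D1}. He
considered abelian varieties glued from two polarized abelian varieties
$(B,L)$, $(B',L')$ of the same type $\delta$ and degree $d$. Their theta
function has the form
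\begin{equation}
\sum_{a}\theta_a(z)\theta'_a(w),
\label{intro}
\end{equation}
where $\{\theta_a\}$, $\{\theta'_a\}$ are bases of $H^0(B,L)$, $H^0(B',L')$. It
is singular along the product of the two base loci, so that $c\leq 2d$ when
both dimensions are at least $d$. For $\delta=(2),(3),(2,2)$ Debarre proved
that in general there are no other singular points and that one obtains
components of $N_{g-2d}$ (see also \cite{P}). This adds $c=8$ to the list.

Two difficulties stand in the way of the other values. The first is to exclude
unexpected singular points of (\ref{intro}) for large $d$. By the heat equation
such a point, if it persists when $B$ varies, produces a member of $|L|$ with
a point of multiplicity at least three. We prove that on a general $(B,L)$ of
dimension $n$, of any type, the pairs of a member and such a point form a
variety of dimension at most $d-1-n$. The proof is an induction on $n$ by the
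rank one degenerations of Mumford \cite{M}. Degenerations were applied to base
loci of type $(1,\dots,1,d)$ in \cite{DHS}.

The second difficulty is parity. For general $B$, $B'$ the function
(\ref{intro}) is locally a quadratic form of rank $2d$, so $c$ is even. To gain
exactly one dimension we need $B'$ with a finite base locus on which the
differentials $d\theta'_a$ have corank one somewhere and corank two nowhere.
We build it from two tangent translates of a curve of genus $2$. This gives
$c=2d-1$ for all $d\geq3$.

These examples are not simple. For even $c$ and large $g$ we also construct
simple ones, from coverings of elliptic curves of degree $c/2$.

The contents of the sections are as follows. Section 2 fixes notation on theta
functions. The problem and our three theorems are stated in section 3. Double
points of members of $|L|$ are counted in section 4 and triple points in
section 5. Debarre's loci are treated in section 6. The special variety $B'$ is
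constructed in section 7 and the problem is solved in section 8. Section 9
contains the simple examples and section 10 lists questions left open.

\section{Theta Functions}
We collect here the standard facts that we need. A reference is \cite{BL}.

Let $\HH_n$ be the Siegel upper half space and $\e(x)=\exp(2\pi ix)$. Let
$M_0\subset M_1$ be lattices of rank $n$ in $\R^n$, with duals $M_0^*$, $M_1^*$,
and write
\[
G=M_1/M_0\simeq\Z/d_1\oplus\cdots\oplus\Z/d_r,\qquad 1<d_1\,|\cdots|\,d_r .
\]
We call $\delta=(d_1,\dots,d_r)$ the type and $d=|G|$ the degree. For
$\tau\in\HH_n$ set
\[
B_\tau=\C^n/(\tau M_0+M_1^*),\qquad
\theta_a(z,\tau)=\sum_{m\in a}\e\left(\tfrac12{}^tm\tau m+{}^tmz\right),
\quad a\in G.
\]
The $\theta_a$ are a basis of sections of an ample line bundle $L_\tau$ on
$B_\tau$, whose elementary divisors are $(1,\dots,1,d_1,\dots,d_r)$. Its base
scheme is denoted by $\Bs L_\tau$. A real linear change of coordinates brings
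the lattices to the standard form
\begin{equation}
M_0=\Z^n,\qquad M_1=\diag(d_1,\dots,d_r,1,\dots,1)^{-1}\Z^n.
\label{standard}
\end{equation}
For $m\in M_1$, $l\in M_0^*$ we have
\begin{equation}
\theta_a(z+\tau m)=\e\left(-\tfrac12{}^tm\tau m-{}^tmz\right)\theta_{a+m}(z),
\qquad
\theta_a(z+l)=\e({}^tal)\theta_a(z).
\label{heisenberg}
\end{equation}
Write $H_z(s)$ for the Hessian matrix of $s=\sum c_a\theta_a$ at $z$. For a
symmetric matrix $S$ the heat equation reads
\begin{equation}
4\pi i\,\frac{d}{d\epsilon}s(z,\tau+\epsilon S)\Big|_{\epsilon=0}
=\tr\left(SH_z(s)\right).
\label{heat}
\end{equation}

If $M_0=M_1=M\subset\R^g$ and $T\in\HH_g$, there is a single function
$\theta_M(u,T)$. It defines the theta divisor of a principally polarized abelian
variety $A_{M,T}$. Up to a linear change of coordinates $T\mapsto A_{M,T}$ is
the usual map $\HH_g\to\A_g$. We write $\theta$ for Riemann's function
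$\theta_{\Z^g}$, and $\vartheta$ when $g=1$.

\vskip3mm
\noindent
{\bf Example}\hskip3mm
Let $M_1=\Z^n$ and $M_0=\Lambda_n:=\{m\in\Z^n\,|\,\sum m_i\equiv0 \bmod d\}$.
The type is $(d)$. With $\omega=\e(1/d)$ and $v={}^t(1/d,\dots,1/d)$ we have
\begin{equation}
\theta(z+jv,\tau)=\sum_{a\in\Z/d}\omega^{ja}\theta_a(z,\tau),\qquad j\in\Z/d.
\label{cyclic}
\end{equation}
So these $d$ translates are another basis of $H^0(B_\tau,L_\tau)$, and their sum
is $d\cdot\theta_{\Lambda_n}$.
\vskip3mm

``Almost every'' refers to Lebesgue measure. For almost every $\tau$ we have
$\End(B_\tau)=\Z$. Then $B_\tau$ is simple and its N\'eron-Severi group has rank
one. A negative upper bound for a dimension means that the set is empty.

\section{Andreotti-Mayer Loci}
The closed subsets
\[
N_k=\{(A,\Theta)\in\A_g\,|\,\dim\Sing\Theta\geq k\}
\]
form a decreasing chain, and $N_{g-1}$ is empty since $\Theta$ is reduced.

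\begin{problem}{\rm (\cite[\S7]{G1}, \cite[\S5]{G2})}
Is $N_k\neq N_{k+1}$ for all $0\leq k\leq g-2$?
\end{problem}

Our main result is an affirmative answer.

\begin{theorem}\label{main}
For any $g\geq2$ and $0\leq k\leq g-2$ there exists $(A,\Theta)\in\A_g$ with
$\dim\Sing\Theta=k$.
\end{theorem}

We recall Debarre's loci. Take pairs $M_0\subset M_1\subset\R^n$ and
$M_0'\subset M_1'\subset\R^{n'}$ of the same type $\delta$, identify their
quotients with $G$, and put $g=n+n'$. Let $M\subset M_1\oplus M_1'$ consist of
the pairs having the same class in $G$. For $T=\diag(\tau,\tau')$ there is an
isogeny $\pi:B_\tau\times B_{\tau'}\to A_{M,T}$ and
\begin{equation}
\theta_M((z,w),T)=\sum_{a\in G}\theta_a(z,\tau)\theta_a(w,\tau').
\label{glue}
\end{equation}
The image $\A^\delta_{n,n'}$ of $\HH_n\times\HH_{n'}$ is an irreducible closed
subvariety of $\A_g$ of codimension $nn'$. It parametrizes the varieties
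containing an abelian subvariety of dimension $n$ with induced polarization of
type $\delta$ \cite{D1}.

\begin{theorem}\label{even}
Let $\delta$ be any type of degree $d\geq2$ and let $n,n'\geq d$.

\noindent
(i) For almost every $(\tau,\tau')$ the base schemes $\Bs L_\tau$,
$\Bs L_{\tau'}$ are non-empty and smooth of pure codimension $d$, and
$\pi^{-1}(\Sing\Theta)=\Bs L_\tau\times\Bs L_{\tau'}$.

\noindent
(ii) If $g>2d$, then $\A^\delta_{n,n'}$ is an irreducible component of
$N_{g-2d}$.
\end{theorem}

For $\delta=(2),(3),(2,2)$ this is Debarre's theorem. Our last result concerns
simple abelian varieties.

\begin{theorem}\label{simple}
For $d\geq2$ and $g\geq3d-2$ there exists $(A,\Theta)\in\A_g$ with $\End(A)=\Z$
and $\dim\Sing\Theta=g-2d$.
\end{theorem}

\section{Double Points}
In this section and the next we fix a type $\delta$ of degree $d\geq2$. A double
point means a point of multiplicity exactly two. We set
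\begin{align*}
J(\tau)&=\{(s,z)\in|L_\tau|\times B_\tau\,|\,\mult_zs=2\},\\
I(\tau)&=\{(s,z)\in|L_\tau|\times B_\tau\,|\,\mult_zs\geq3\}.
\end{align*}
We use the heat equation in the manner of \cite{AM}, through the following
lemma.

\begin{lemma}\label{sard}
Let $X$ be a complex manifold, $Y$ a locally closed analytic subset of
$\HH_n\times X$ and $p$ a holomorphic map from $\HH_n\times X$ to a complex
manifold. Then $Y$ is a countable union of complex submanifolds, called strata,
on each of which $p$ has constant rank. For almost every $\tau$ the projection of
each stratum to $\HH_n$ is a submersion at all points over $\tau$.
\end{lemma}
\pf
Remove from each component of $Y$ the singular points and the points where the
rank of $p$ is not maximal, and repeat with what was removed. The second
assertion is Sard's theorem.
\qed

\begin{lemma}\label{finite}
Suppose that $B_\tau$ is simple. Let $s\in|L_\tau|$ and let $Q\neq0$ be a
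symmetric matrix. Then $s$ has only finitely many double points $z$ with
$H_z(s)\in\C Q$.
\end{lemma}
\pf
These points form a constructible set. Suppose that it contains an irreducible
curve $\Gamma$. Differentiating $ds=0$ along $\Gamma$ shows that the tangent
lines of $\Gamma$ lie in the kernel of $Q$. So a non-zero invariant one form
vanishes on $\Gamma$, and $\Gamma-\Gamma$ generates a proper non-zero abelian
subvariety. This is impossible.
\qed

\begin{prop}\label{double}
For almost every $\tau\in\HH_n$ the following hold.

\noindent
(i) No member of $|L_\tau|$ has a double point on $\Bs L_\tau$.

\noindent
(ii) $\dim J(\tau)\leq d-2$.
\end{prop}
\pf
Let $Y$ be the set of $(\tau,c,z)\in\HH_n\times\C^d\times\C^n$ such that $z$ is a
double point of $s=\sum c_a\theta_a$, and let $p(\tau,c,z)=(\tau,c)$. Take $\tau$
as in Lemma \ref{sard} with $B_\tau$ simple. Let $(S,\dot c,\dot z)$ be tangent
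to a stratum and put $\dot s=\sum\dot c_a\theta_a$. Differentiating $s(z)=0$ and
using $ds(z)=0$ and (\ref{heat}), we get
\begin{equation}
\tr\left(SH_z(s)\right)+4\pi i\,\dot s(z)=0.
\label{variation}
\end{equation}

(i) At a point over $\tau$ every $S$ occurs. If $z$ is a base point then
$\dot s(z)=0$, hence $H_z(s)=0$. This contradicts $\mult_zs=2$.

(ii) Let $Y_\tau$ be the fiber of $Y$. We have to show $\dim Y_\tau\leq d-1$.
Since there are countably many strata, we can find a point $x=(\tau,c,z)$ at
which $Y_\tau$ is smooth of maximal dimension and near which it coincides with
the fiber of one stratum. The map $p$ sends the germ of this stratum at $x$
submersively onto a germ of manifold. Let $W$ be the tangent space of the
latter at $(\tau,c)$ and $\Phi$ the fiber of $p$ through $x$. Put
$W_0=W\cap\{S=0\}$ and $k=\dim W_0$. Then $\dim Y_\tau=k+\dim\Phi$.

Each $(S,\dot c)\in W$ lifts to a tangent vector at each point of $\Phi$. So
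(\ref{variation}) holds for all $z\in\Phi$ and all $(S,\dot c)\in W$. By (i) the
map $\varphi=[\theta_a]$ to $\PP^{d-1}$ is defined on $\Phi$. Taking $S=0$ we see
that $\varphi(\Phi)$ lies in the linear space annihilated by $W_0$, which has
dimension $d-1-k$. Taking arbitrary $S$ we see that the matrices $H_z(s)$ are
proportional to each other along a fiber of $\varphi|_\Phi$. These fibers are
discrete by Lemma \ref{finite}. Hence $\dim\Phi\leq d-1-k$.
\qed

\section{Triple Points}
The goal of this section is the following estimate.

\begin{prop}\label{triple}
For $n\geq r$ and $\tau$ outside a proper analytic subset of $\HH_n$,
\[
\dim I(\tau)\leq d-1-n.
\]
In particular $I(\tau)$ is empty if $n\geq d$.
\end{prop}

The divisors which are triple along a whole component need a separate count.

\begin{lemma}\label{component}
If $\End(B_\tau)=\Z$, the members of $|L_\tau|$ having a component of
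multiplicity at least three form a set of dimension at most $d-1-2n$.
\end{lemma}
\pf
Let $P$ be the ample generator of the N\'eron-Severi group, $h=\chi(P)$ and
$L_\tau\equiv mP$. Then $d=m^nh$. The members in question are $3C+C'$ with
$C\equiv kP$, $k\geq1$, and $C'$ effective. If $m>3k$ they depend on at most
\[
(n+k^nh-1)+((m-3k)^nh-1)\leq d+n-2-(3^n-1)k^nh\leq d-1+n-3^n
\]
parameters, and $3^n\geq3n$. If $m=3k$, then $C$ moves in finitely many linear
systems, of dimension $k^nh-1=d-1-(3^n-1)k^nh\leq d-1-2n$.
\qed

\noindent
{\it Proof of Proposition \ref{triple}.}
The sets $I(\tau)$ are the fibers of a proper holomorphic map. By semicontinuity
it suffices to find one good $\tau$ for each $n$. We use the form
(\ref{standard}) and induction on $n$.

For $n=r$ take $\tau$ diagonal. Then $L_\tau$ is the exterior product of line
bundles of degrees $d_i\geq2$ on elliptic curves $E_i$. At each point of $E_i$
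there is a non-vanishing section. There is also a section with a simple zero,
except at four points when $d_i=2$, and at those there is a section with a
double zero. Suppose that exactly $k$ coordinates of $z$ are not exceptional.
Such $z$ form a set of dimension at most $k$. Products of the above sections have
$1+r+\binom k2$ distinct monomials of degree $\leq2$ as their leading terms at
$z$. So $\mult_zs\geq3$ imposes at least this many independent conditions, and
the corresponding part of $I(\tau)$ has dimension at most
\[
k+(d-1)-1-r-\binom k2\leq d-1-r.
\]

Now choose $\tau\in\HH_n$ with $\End(B_\tau)=\Z$ which satisfies both the desired
estimate and Proposition \ref{double}. Take a general $b\in\C^n$ and, for
$\operatorname{Im}t\gg0$, put
\[
\tau_t=\begin{pmatrix}\tau&b\\{}^tb&t\end{pmatrix}\in\HH_{n+1}.
\]
Let $(z,y)$ be the coordinates of $\C^n\times\C$ and set $U=\e(y+t/2)$,
$V=\e(-y+t/2)$, $q=UV=\e(t)$. The section of $L_{\tau_t}$ having the same
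coefficients $c_a$ as $s=\sum c_a\theta_a(z,\tau)$ is
\begin{equation}
F=\sum_{k\in\Z}U^{k(k+1)/2}V^{k(k-1)/2}s(z+kb).
\label{series}
\end{equation}
This series is holomorphic in $(c,z,U,V)$ for $|UV|$ small. Every point of
$B_{\tau_t}$ has a representative $\tau_t\alpha+\beta$ with
$\alpha\in[-\frac12,\frac12]^{n+1}$ and $\beta$ in a fixed bounded subset of
$\R^{n+1}$. For this representative
\begin{equation}
z,\ U,\ V\quad\hbox{are bounded independently of }t.
\label{bounded}
\end{equation}

The vector field $\partial=U\partial_U-V\partial_V$ is tangent to the fibers of
$q$ and equals $(2\pi i)^{-1}\partial_y$ for $q\neq0$. It multiplies the $k$-th
term of (\ref{series}) by $k$. Hence $F_1=(\partial^2+\partial)F/(2U)$ is
holomorphic, and $F_1=s(z+b)$ at $U=V=0$. Let ${\cal W}$ be the analytic set of
points $([c],z,U,V)$ at which $F_1$ and all derivatives of $F$ of order $\leq2$
with respect to $\partial_{z_1},\dots,\partial_{z_n},\partial$ vanish. For
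$q\neq0$ its fiber ${\cal W}_q$ is a covering space of $I(\tau_t)$. We claim that
\begin{equation}
\dim{\cal W}_0\leq d-2-n.
\label{central}
\end{equation}
On $UV=0$ we have $F=s(z)+Us(z+b)+Vs(z-b)$.

First let $U=V=0$. The equations give $(s,z)\in I(\tau)$ and $s(z+b)=0$. For
general $b$ the last equation fails at a chosen point of each component of
$I(\tau)$. So this part has dimension at most $\dim I(\tau)-1\leq d-2-n$.

Next let $U\neq0$, $V=0$. The vanishing of $F$, $\partial F$ and their first
$z$-derivatives says that $s$ is singular at both $z$ and $z+b$. The second
$z$-derivatives give
\[
H_z(s)+UH_{z+b}(s)=0.
\]
So the two Hessians are both non-zero or both zero.

If they are non-zero, $U$ is determined by $(s,z)$. Consider the variety of
triples $(s,z_1,z_2)$ such that $z_1$, $z_2$ are double points of $s$ with
proportional Hessians. By Lemma \ref{finite} it maps to $J(\tau)$ with finite
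fibers, so its dimension is at most $d-2$. The fiber of $z_2-z_1$ over the general
point $b$ has dimension at most $d-2-n$.

If they are zero, $U$ is arbitrary. Let $\Sigma_e\subset|L_\tau|$ be the set of
$s$ over which the fiber of $I(\tau)$ has dimension $e$. The triples
$(s,z_1,z_2)$ with $s\in\Sigma_e$ and $(s,z_i)\in I(\tau)$ form a set of
dimension at most $\dim\Sigma_e+2e$. Imposing $z_2-z_1=b$ and adding $U$ leaves
dimension at most
\[
\dim\Sigma_e+2e-n+1.
\]
For $e\leq n-2$ this is at most $d-2-n$, because
$\dim\Sigma_e+e\leq\dim I(\tau)\leq d-1-n$. For $e=n-1$ the same bound follows
from Lemma \ref{component}.

The case $U=0$, $V\neq0$ is the same with $-b$ in place of $b$. This proves
(\ref{central}).

Suppose that $I(\tau_t)$ has a component of dimension $>d-2-n$ for a sequence of
$t$ with $\operatorname{Im}t\to\infty$. Choose a point on each. By
(\ref{bounded}) a subsequence of their representatives converges to a point of
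${\cal W}_0$. The local dimension of the fibers of $q:{\cal W}\to\C$ is upper
semicontinuous, so this contradicts (\ref{central}). Hence some $\tau_t$
satisfies the estimate for $n+1$.
\qed

\begin{cor}\label{base}
Let $n\geq d$. For almost every $\tau$ the differentials $d\theta_a$, $a\in G$,
are linearly independent at every base point. The scheme $\Bs L_\tau$ is
non-empty and smooth of pure codimension $d$, and it is irreducible if $n>d$.
\end{cor}
\pf
A linear relation would give a member of $|L_\tau|$ singular at a base point.
Propositions \ref{double} (i) and \ref{triple} exclude this. An intersection of
$d$ ample divisors is non-empty for $d\leq n$ and connected for $d<n$.
\qed

\section{Singular Loci of Even Codimension}
We now study the function (\ref{glue}) and prove Theorem \ref{even}. In the next
proposition $\tau'$ is arbitrary. This will matter in section 8.

\begin{prop}\label{sing}
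Let $n\geq d$ and fix any $\tau'\in\HH_{n'}$. For almost every $\tau\in\HH_n$,
\[
\pi^{-1}(\Sing\Theta)=
\Big\{(z,w)\ \Big|\ w\in\Bs L_{\tau'},\
\sum_a\theta_a(z,\tau)\,d\theta_a(w,\tau')=0\Big\}.
\]
\end{prop}
\pf
Apply Lemma \ref{sard} to the set of $(\tau,z,w)$ at which (\ref{glue}) and its
first derivatives in $z$ and $w$ vanish. Take $\tau$ as in the lemma with
$I(\tau)=\emptyset$, and a singular point $(z,w)$. The section
$s=\sum_a\theta_a(w,\tau')\theta_a(\cdot,\tau)$ satisfies $s(z)=0$, $ds(z)=0$.
Differentiating the equation $\theta_M=0$ along the stratum gives
$\tr(SH_z(s))=0$ for every symmetric $S$. So $H_z(s)=0$, and $I(\tau)=\emptyset$
forces $s=0$. Thus $w$ is a base point. For such $w$ the only remaining condition
is the vanishing of the $w$-derivatives.
\qed

\noindent
{\it Proof of Theorem \ref{even}.}
(i) This follows from Corollary \ref{base} and Proposition \ref{sing}.

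(ii) We may assume $n>d$. By (i) and the closedness of $N_{g-2d}$ we have
$\A^\delta_{n,n'}\subset N_{g-2d}$. Take $T_0=\diag(\tau,\tau')$ as in (i) with
$B_\tau$ and $B_{\tau'}$ simple. It is enough to show that the inverse image of
$N_{g-2d}$ in $\HH_g$ coincides with $\HH_n\times\HH_{n'}$ near $T_0$. If not, it
contains a holomorphic arc through $T_0$ of the form
\[
T(\epsilon)=
\begin{pmatrix}\tau(\epsilon)&\epsilon^k\xi(\epsilon)\\
\epsilon^k\,{}^t\xi(\epsilon)&\tau'(\epsilon)\end{pmatrix},
\qquad k\geq1,\quad \xi:=\xi(0)\neq0.
\]
The singular loci form a proper family over the arc. Some irreducible component
of this family dominates the arc and has fibers of dimension $\geq g-2d$. By (i)
its central fiber contains a component $\pi(\Bs L_\tau\times Y')$ of
$\Sing\Theta$, where $Y'$ is a component of $\Bs L_{\tau'}$. Here we use the
irreducibility of $\Bs L_\tau$. So every $(z,w)\in\C^g$ lying over
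$\Bs L_\tau\times Y'$ is a limit of singular points with $\epsilon\neq0$.

Put $x_a=\theta_a(z,\tau(\epsilon))$ and $y_a=\theta_a(w,\tau'(\epsilon))$. By
(\ref{heat}) and (\ref{glue}),
\[
\theta_M((z,w),T(\epsilon))=\sum_ax_ay_a+
\frac{\epsilon^k}{2\pi i}\sum_a{}^t\nabla x_a\,\xi\,\nabla y_a
+O(\epsilon^{k+1}).
\]
Near the limit point the vectors $\nabla x_a$ are independent, and so are the
$\nabla y_a$. The vanishing of the gradient of $\theta_M$ therefore gives
$x_a,y_a=O(\epsilon^k)$ at the singular points. Dividing $\theta_M=0$ by
$\epsilon^k$ and passing to the limit we obtain
\[
\sum_a{}^t\nabla\theta_a(z,\tau)\,\xi\,\nabla\theta_a(w,\tau')=0
\]
for all $z$ over $\Bs L_\tau$ and $w$ over $Y'$.

Translate $z$ alone by $\tau M_1+M_0^*$, which preserves the base locus. By
(\ref{heisenberg}) the vectors $\nabla\theta_a(z,\tau)$ are then, up to a common
factor, shifted in $a$ and multiplied by a character of $G$. These operations
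span all $d\times d$ matrices. Hence
\begin{equation}
{}^t\nabla\theta_a(z,\tau)\,\xi\,\nabla\theta_{a'}(w,\tau')=0
\qquad\hbox{for all }a,a'\in G.
\label{conormal}
\end{equation}
The conormal spaces of a non-empty smooth proper closed subvariety of a simple
abelian variety span the cotangent space. Otherwise a non-zero invariant vector
field would be tangent to the subvariety, and its stabilizer would have positive
dimension. Applying this to $\Bs L_\tau$ and $Y'$, we get $\xi=0$ from
(\ref{conormal}), a contradiction.
\qed

\section{Tangent Translates in Genus 2}
In this section $d\geq3$. We construct the polarized abelian variety which is
responsible for odd codimension.

\begin{lemma}\label{genus2}
There exists $\Omega\in\HH_2$ such that the curves
\[
C_j=\{x\,|\,\theta(x+jv,\Omega)=0\}\subset\C^2/(\Omega\Z^2+\Z^2),
\qquad j\in\Z/d,
\]
have the following properties.

\noindent
(i) Each $C_j$ is smooth.

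\noindent
(ii) No three of them have a common point.

\noindent
(iii) $C_0$ and $C_1$ are tangent at some point.
\end{lemma}
\pf
We take $\Omega_{11}=\Omega_{22}=t$ and put $q=\e(t)$, $\kappa=\e(\Omega_{12})$,
$U_i=\e(x_i+t/2)$, $V_i=\e(-x_i+t/2)$. Then $U_iV_i=q$ and
\[
\theta(x,\Omega)=\sum_{k,l\in\Z}\kappa^{kl}\,
U_1^{k(k+1)/2}V_1^{k(k-1)/2}U_2^{l(l+1)/2}V_2^{l(l-1)/2}.
\]
Translation by $jv$ multiplies $U_i$ by $\zeta=\omega^j$ and $V_i$ by
$\zeta^{-1}$. We let $q$ be small and $\kappa$ close to
\[
\kappa_0=\frac{4\omega}{(1+\omega)^2}=\frac1{\cos^2(\pi/d)}>1.
\]
As in (\ref{bounded}) every point has a representative with $U_i$, $V_i$
uniformly bounded. By compactness (i) and (ii) hold for all $(q,\kappa)$ near
$(0,\kappa_0)$ once their defining equations are shown to have no solution at
$(0,\kappa_0)$. Here derivatives are taken with respect to
$U_i\partial_{U_i}-V_i\partial_{V_i}$.

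The locus $q=0$ is the union of four planes, with coordinates $X\in\{U_1,V_1\}$
and $Y\in\{U_2,V_2\}$. On each of them the series becomes
\[
1+X+Y+\lambda XY,\qquad\lambda=\kappa_0^{\pm1}\neq1.
\]
Its derivatives $X(1+\lambda Y)$ and $Y(1+\lambda X)$ vanish together only at
$X=Y=0$ and $X=Y=-1/\lambda$. The values there are $1$ and $1-1/\lambda$. This
gives (i). The translates are, up to exchanging $\zeta$ and $\zeta^{-1}$,
\[
1+\zeta(X+Y)+\zeta^2\lambda XY\qquad\hbox{or}\qquad
\zeta^{-1}\left(Y+\zeta(1+\lambda XY)+\zeta^2X\right).
\]
For fixed $X$, $Y$ each involves a non-zero polynomial in $\zeta$ of degree at
most two. This gives (ii).

The function $\theta(x,\Omega)$ is symmetric in $x_1$, $x_2$. On the diagonal
$x_1=x_2$, which is stable under translation by $v$, its differential is thus a
multiple of $dx_1+dx_2$. For (iii) it suffices that $C_0$ and $C_1$ meet on the
diagonal. Let $h(U,\kappa,q)$ be the restriction of the series to $U_1=U_2=U$,
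$V_1=V_2=q/U$. Then $h(U,\kappa,0)=1+2U+\kappa U^2$. At $q=0$ the two equations
\[
h(U,\kappa,q)=h(\omega U,\kappa,q)=0
\]
in the two unknowns $U$, $\kappa$ have the isolated solution
$U=-(1+\omega)/(2\omega)$, $\kappa=\kappa_0$. So they have a nearby solution for
every small $q$.
\qed

\begin{prop}\label{corank}
There exists a polarized abelian variety $(B_{\tau'},L_{\tau'})$ of dimension $d$
and type $(d)$ such that $\Bs L_{\tau'}$ is finite, the rank of $\{d\theta_a\}$ is
at least $d-1$ at every base point, and the rank is $d-1$ at some base point.
\end{prop}
\pf
Use the lattices $\Lambda_d\subset\Z^d$ and
$\tau'=\diag(\Omega,\tau_1,\dots,\tau_{d-2})$, with $\Omega$ as in Lemma
\ref{genus2} and any $\tau_i\in\HH_1$. By (\ref{cyclic}) a basis of sections is
\[
s_j(x,w)=\theta(x+jv,\Omega)\prod_{i=1}^{d-2}\vartheta(w_i+j/d,\tau_i),
\qquad j\in\Z/d.
\]
At a given point the first factor vanishes for at most two $j$, and each of the
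other $d-2$ factors for at most one $j$. At a base point, therefore, all these
bounds are attained and each $s_j$ has exactly one vanishing factor. In
particular $x\in C_j\cap C_k$ for some $j\neq k$. These curves are smooth and
ample, hence irreducible, and they are distinct since the polarization is
principal. So the base locus is finite.

At a base point $d-2$ of the differentials are non-zero multiples of
$dw_1,\dots,dw_{d-2}$. The other two are non-zero conormal vectors of $C_j$ and
$C_k$. The rank is $d$ if the curves are transversal at $x$ and $d-1$ if they are
tangent. The latter occurs: take for $x$ the point of Lemma \ref{genus2} (iii)
and let $w_i$ be a zero of $\vartheta(w_i+(i+1)/d,\tau_i)$.
\qed

\section{Proof of Theorem \ref{main}}
Put $c=g-k$, so that $2\leq c\leq g$. Products give $c=2$ and hyperelliptic
Jacobians give $c=3$ \cite{AM}. The value $c=g\geq4$ occurs because $N_0$ is a
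divisor \cite{B} while $N_1$ has codimension at least two \cite{M}.

If $c=2d\geq4$, apply Theorem \ref{even} (i) with $\delta=(d)$, $n=g-d$ and
$n'=d$.

There remains $c=2d-1$ with $d\geq3$ and $c<g$. Then $n=g-d\geq d$. Take $\tau'$
as in Proposition \ref{corank}, and $\tau\in\HH_n$ satisfying Corollary \ref{base}
and Proposition \ref{sing} for the type $(d)$. Then
\[
\pi^{-1}(\Sing\Theta)=\bigcup_{w\in\Bs L_{\tau'}}Z_w\times\{w\},
\]
a finite union, where $Z_w\subset B_\tau$ is the common zero set of a space of
sections of $L_\tau$ whose dimension is the rank of $\{d\theta_a(w,\tau')\}$. If
this rank is $d$, then $Z_w=\Bs L_\tau$ has dimension $n-d$. If it is $d-1$, then
$Z_w$ is non-empty and its components have dimension at least $n-d+1$. Its
intersection with one more ample divisor is $\Bs L_\tau$, so
$\dim Z_w=n-d+1$. Since rank $d-1$ occurs,
\[
\dim\Sing\Theta=n-d+1=g-c=k.\qquad\hbox{\rule[-2pt]{3pt}{6pt}}
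\]

\section{Coverings of Elliptic Curves}
Here we prove Theorem \ref{simple}. Let $d\geq2$ and $g\geq3d-2$. The examples are
varieties $A_{\Lambda_g,T}$, whose theta function is, by (\ref{cyclic}),
\begin{equation}
\theta_{\Lambda_g}(u,T)=\frac1d\sum_{j\in\Z/d}\theta(u+jv,T).
\label{average}
\end{equation}
The matrix $T$ will come from a covering of degree $d$ of an elliptic curve. For
$d=2$ examples from bielliptic curves go back to \cite{B,D1}. We begin with the
upper bound.

\begin{lemma}\label{upper}
If $T=\diag(\tau_1,\dots,\tau_g)$, the theta divisor of $A_{\Lambda_g,T}$
satisfies $\dim\Sing\Theta\leq g-2d$.
\end{lemma}
\pf
Put $P_j(u)=\prod_i\vartheta(u_i+j/d,\tau_i)$ and let $u$ be a singular point of
$\sum_jP_j=0$. For each $i$ the $i$-th factor vanishes for at most one $j$.

Suppose that all $P_j(u)$ vanish. If the $i$-th factor were the only vanishing
factor of some $P_j$, the $u_i$-derivative of the sum would be non-zero. So every
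$P_j$ has two vanishing factors, and $2d$ coordinates lie in discrete sets. These
points form a set of dimension at most $g-2d$.

Otherwise $[P_j(u)]$ is a point of the hyperplane $\sum p_j=0$ of $\PP^{d-1}$. Fix
such a point $[p_j]$. Each $u_i$ is either a zero of some
$\vartheta(u_i+j/d,\tau_i)$ or a solution of
\[
\sum_jp_j\,\frac{\vartheta'}{\vartheta}(u_i+j/d,\tau_i)=0.
\]
The left hand side has a pole, so it is not identically zero. Hence
$u\mapsto[P_j(u)]$ has discrete fibers, and these points form a set of dimension
at most $d-2\leq g-2d$.
\qed

Let $E_i=\C/(\Z+\tau_i\Z)$, $i\in\Z/g$. The elliptic function
\[
f_i(x)=\left(\frac{\vartheta(x,\tau_i)}{\vartheta(x+1/d,\tau_i)}\right)^d
\]
has divisor $d\,p_i-d\,q_i$, with $p_i=(1+\tau_i)/2$ and $q_i=p_i-1/d$. Take local
coordinates $\xi_i$ at $p_i$ and $\eta_i$ at $q_i$ with $f_i=\xi_i^d$ and
$f_i=\eta_i^{-d}$. For small $\epsilon_i\neq0$ we join the $E_i$ in a ring by the
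plumbing $\eta_i\xi_{i+1}=\epsilon_i$ and obtain a curve $C$ of genus $g+1$. On the
$i$-th neck we have $f_{i+1}=\epsilon_i^df_i$. So the functions
$(\epsilon_1\cdots\epsilon_{i-1})^{-d}f_i$, $1\leq i\leq g$, define a map
\[
f:C\longrightarrow E=\C^*/(\epsilon_1\cdots\epsilon_g)^{d\Z}.
\]
The part of $C$ between the middle circles of two consecutive necks covers an
annulus with degree $d$, and these annuli tile $E$. Thus $\deg f=d$.

For $1\leq i\leq g$ let $\alpha_i$, $\beta_i$ be the sides of a period
parallelogram of $E_i$ containing $p_i$ and $q_i$ in its interior, with $\alpha_i$
on the real axis. Let $\alpha_0$ be the middle circle of a neck and $\beta_0$ a
cycle running once around the ring inside the parallelograms. They form a
symplectic basis. Let $\omega_0,\dots,\omega_g$ be the normalized holomorphic
forms and put
\[
T=\Big(\int_{\beta_i}\omega_k\Big)_{1\leq i,k\leq g}\in\HH_g .
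\]
We use the standard fact \cite[Chapter III]{F} that $T$ extends holomorphically in
$(\tau_i,\epsilon_i)$ to the points where some $\epsilon_i$ vanish, and is there
the period matrix of the normalization of the nodal curve. In particular
$T=\diag(\tau_1,\dots,\tau_g)$ when all $\epsilon_i$ are zero.

\begin{lemma}\label{lower}
If all $\epsilon_i$ are non-zero, the theta divisor of $A_{\Lambda_g,T}$ satisfies
$\dim\Sing\Theta\geq g-2d$.
\end{lemma}
\pf
The forms $\frac1{2\pi\sqrt{-1}\,d}\,\frac{df_i}{f_i}$ glue to a holomorphic form on
$C$. Its period is $1$ on $\alpha_0$, $0$ on $\alpha_i$, and $1/d$ modulo $\Z$ on
$\beta_i$, for $1\leq i\leq g$. So it is $\omega_0$. With
$t=\int_{\beta_0}\omega_0$, Riemann's theta function of $C$ is therefore
\begin{equation}
\sum_{j\in\Z/d}\theta(u+jv,T)\,\psi_j(y),\qquad
\psi_j(y)=\sum_{k\equiv j\bmod d}\e\left(\tfrac12k^2t+ky\right),
\label{jacobian}
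\end{equation}
where $u\in\C^g$ and $y\in\C$. The $\psi_j$ are linearly independent.

The cycle $\alpha_0$ is the full inverse image of a non-trivial cycle of $E$. For
$k\geq1$ the trace of $\omega_k$ is a holomorphic form on $E$ with period zero on
that cycle, so it vanishes. Hence $f^*\operatorname{Pic}^0(E)$ is the image of the
$y$-axis in the Jacobian of $C$.

Let $D$ be an effective divisor of degree $g-2d$ on $C$ and let
$e\in\operatorname{Pic}^2(E)$. Then $D+f^*e$ has degree $g$ and at least two
independent sections. By Riemann's singularity theorem it gives a singular point
of the zero set of (\ref{jacobian}). Since $\omega_1,\dots,\omega_g$ are
independent, the $u$-coordinates of these points fill a set $Z$ of dimension
$g-2d$ as $D$ varies. Varying $e$ shows that (\ref{jacobian}) is singular along
$Z\times\C$. By the independence of the $\psi_j$, each $\theta(u+jv,T)$ vanishes on
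$Z$ together with its gradient. The same is then true of (\ref{average}).
\qed

\noindent
{\it Proof of Theorem \ref{simple}.}
Let $(\tau_i,\epsilon_i)$ range over a small polydisc centered at a point with all
$\epsilon_i=0$. By Lemmas \ref{upper}, \ref{lower} and semicontinuity,
$\dim\Sing\Theta=g-2d$ whenever all $\epsilon_i$ are non-zero.

An endomorphism of $A_{\Lambda_g,T}$ is given by an endomorphism $\rho$ of the
lattice $\Lambda_g\oplus\Lambda_g^*$. There are countably many $\rho$, and each is
complex linear on an analytic subset of the polydisc. So at almost every point
each endomorphism comes from a $\rho$ which is complex linear on the whole
polydisc. Take such a $\rho$.

At $\epsilon=0$ and very general $\tau_i$ the variety is isogenous to a product of
pairwise non-isogenous elliptic curves without complex multiplication. Hence
$\rho$ acts on both summands by one rational matrix
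$\lambda=\diag(\lambda_1,\dots,\lambda_g)$. Complex linearity then means
$\lambda T=T\lambda$ on the whole polydisc. If only $\epsilon_i$ is non-zero,
$1\leq i<g$, the block of $T$ with indices $i$, $i+1$ is the period matrix of a
smooth curve of genus $2$. So $T_{i,i+1}\neq0$ and $\lambda_i=\lambda_{i+1}$. Thus
$\rho$ is a scalar, and $\End(A_{\Lambda_g,T})=\Z$ at almost every point.
\qed

\section{Concluding Remarks}
We have shown that every step of the Andreotti-Mayer chain is strict. For even
codimension $2d<g$ the result is more precise: each polarization type of degree
$d$ and each splitting $g=n+n'$ with $n,n'\geq d$ give an irreducible component of
$N_{g-2d}$. For odd codimension our varieties lie on components of $N_{g-2d+1}$
which are not contained in $N_{g-2d+2}$, but we have not determined these
components.

Ciliberto and van der Geer \cite{CG1,CG2} pay special attention to the components
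whose general member has endomorphism ring $\Z$. By Theorem \ref{simple} such
components of $N_{g-2d}$, not contained in $N_{g-2d+1}$, exist for all $d\geq2$ and
$g\geq3d-2$. The restriction on $g$ comes only from the count in Lemma
\ref{upper}, and we have not settled the range $2d<g<3d-2$. Our construction for
odd codimension always produces non-simple varieties. We do not know whether the
theta divisor of a simple abelian variety of large dimension $g$ can have a
singular locus of dimension exactly $g-5$.

\end{document}
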